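# A hard-sphere Kac chain between two shearing heat reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a chain of particles with three-dimensional velocities. Neighbours undergo random hard-sphere collisions, which conserve momentum and energy. The ends are coupled to Maxwellian thermostats with different temperatures and mean velocities. We prove that the non-equilibrium steady state of a long chain converges to compressible Couette flow. Thus Newton's law of viscosity, Fourier's law and viscous heating hold, with Green–Kubo coefficients proportional to $\sqrt T$. The difference between the thermostats must lie below a threshold that does not depend on the length of the chain. With no smallness condition, we also derive the time-dependent Navier–Stokes–Fourier system for parallel flows, as long as its solution is smooth. The main new tool is a Hardy inequality in an energy coordinate, which takes the place of moment bounds on the steady state.

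## 1. Introduction

Kac [Ka] replaced the mechanics of a gas by a sequence of random binary collisions. Bonetto, Loss and Vaidyanathan [BLV] coupled his model to a Maxwellian thermostat and raised the problem of understanding the steady state that carries heat between two reservoirs. When the collision rate does not depend on the velocities, this state is unique and attracts exponentially fast [CLM, Ev].

Bonetto, Loss and Powell [BLP], extending [BLTV], showed that two large finite reservoirs act like thermostats for a long time. They pointed out that momentum conservation complicates the analysis, and asked about reservoirs in relative motion. Bonetto and Powell [BP] have since extended the approximation to that case. These models have constant collision rates and no spatial extension, so no transport laws can be read from them.

Such laws are the main reason to study the steady state. A long system between two moving reservoirs should transmit a stress proportional to the velocity gradient and a heat flux proportional to the temperature gradient. It should also be heated by friction. We prove these statements for the collision rule of [BLP], with the hard-sphere rate, acting between neighbours on a line.

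Most derivations of transport laws in steady states use closed equations for low moments; see [KMP] and the survey [BLR]. The same is true of the derivation of frictional heating in a noisy harmonic chain [KOS]. For hard spheres the moment equations do not close, and the currents are not gradients. Steady states of a non-gradient system were treated in [KLO], for one bounded conserved quantity. Incompressible Navier–Stokes equations were obtained in [EMY], for finitely many velocities. The chain of Gaspard and Gilbert [GG] has hard-sphere rates but does not conserve momentum; its spectral gap and conductivity were studied by Sasada [S1, S2]. We know of no earlier derivation of viscosity, conduction and viscous heating for collisions that conserve momentum and energy and have unbounded, velocity-dependent rates.

We use Yau's relative entropy method [Y] and Varadhan's non-gradient method [V], combined as in [FUY]. The obstacle is large velocities, as in [OVY]. The energy current is cubic in the velocity and its variance is quintic, so entropy controls neither. Moreover, rare and very hot configurations might carry much of the stationary current. We exclude this by measuring the current at a location that depends on the configuration and retreats towards a thermostat when the chain is hot.

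Section 2 contains the model and the theorems, Section 3 the new inequality, and Section 4 the limitations of the results. The inequality is proved in Section 5 and the theorems in Section 6. The appendices treat the finite chain and construct the equilibrium correctors.

## 2. Model and Results

The particles sit at the sites $x=1,\dots,N-1$ and have velocities $v_x\in\mathbb R^3$. *Bond* $b$ joins $b$ and $b+1$, and we set $g_b=v_b-v_{b+1}$. At rate $|g_b|$ the pair collides and leaves with velocities
$$v_b'=\frac{v_b+v_{b+1}}2+\frac{|g_b|}2n,\qquad v_{b+1}'=\frac{v_b+v_{b+1}}2-\frac{|g_b|}2n,$$
where $n$ is uniform on $\mathbb S^2$. This is the hard-sphere collision law. We call the set of possible outcomes the *collision sphere*, and write
$$\nabla_bF=F(v')-F(v),\qquad \Pi_bF=\int F(v')\,dn,\qquad L_b=|g_b|(\Pi_b-1).$$

Let $\Gamma_{u,T}$ be the Maxwellian with mean $u$ and temperature $T$. The sites $0$ and $N$ hold virtual particles with laws $\Gamma_+=\Gamma_{u_+,T_+}$ and $\Gamma_-=\Gamma_{u_-,T_-}$. The generator is
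$$\mathcal LF=\sum_{b=0}^{N-1}\iint L_bF\;\Gamma_+(dv_0)\,\Gamma_-(dv_N).$$

Put $\xi(v)=(v,|v|^2/2)\in\mathbb R^4$ and $\xi_x=\xi(v_x)$. A collision transfers $\pi_b=\nabla_b\xi_{b+1}$ to the right, and the mean current is
$$j_b=L_b\xi_{b+1}=\tfrac12|g_b|(\xi_b-\xi_{b+1}).$$
There is a unique steady state $\mu_N$. It has a density and finite third moments (Appendix A). The current $(J_N^p,J_N^e)=\mu_N(j_b)\in\mathbb R^3\times\mathbb R$ does not depend on $b$.

Let $\nu$ be the product of standard Gaussians over $\mathbb Z$, and let $\theta_x$ be the shift. The Green–Kubo formula in variational form is
$$\mathcal K(\phi)=\inf_f\frac12\int\nu(dv)\int dn\,|g_0|\Big[\nabla_0\phi(v_1)+\sum_{x}\nabla_0\theta_xf\Big]^2 ,\tag{2.1}$$
where $f$ ranges over smooth, compactly supported functions of finitely many velocities. Define $\eta=\mathcal K(v^{(1)})$ and $\kappa=\mathcal K(|v|^2/2)$. Both $\eta$ and $\frac23\kappa$ lie between $\frac{3\sqrt\pi}4$ and $\frac8{3\sqrt\pi}$ (Appendix B).

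The macroscopic equations, for $r\in[0,1]$, are
$$\partial_\tau u=\partial_r\big(\eta\sqrt T\,\partial_ru\big),\qquad \tfrac32\partial_\tau T=\partial_r\big(\kappa\sqrt T\,\partial_rT\big)+\eta\sqrt T\,|\partial_ru|^2,\tag{2.2}$$
with boundary values $(u_+,T_+)$ at $r=0$ and $(u_-,T_-)$ at $r=1$. Their stationary solution is the classical compressible Couette flow. In terms of a parameter $y\in[0,1]$, it is
$$\begin{gathered}u=(1-y)u_++yu_-,\qquad T=(1-y)T_++yT_-+\frac{\eta}{2\kappa}|u_+-u_-|^2\,y(1-y),\\ r=\frac1I\int_0^y\sqrt T\,dy',\qquad I=\int_0^1\sqrt T\,dy .\end{gathered}\tag{2.3}$$

We say that a sequence of laws *has the profile* $(u,T)$ if, for every continuous $\phi$,
$$\frac1N\sum_{x=1}^{N-1}\phi(x/N)\,\xi_x\longrightarrow\int_0^1\phi\,\big(u,\tfrac12|u|^2+\tfrac32T\big)\,dr\quad\text{in probability.}$$

**Theorem 2.1.** *There is an absolute constant $\Delta_0>0$ with the following property. Suppose that*
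$$|T_-/T_+-1|+|u_+-u_-|/\sqrt{T_+}\le\Delta_0 .$$
*Then the steady states $\mu_N$ have the profile (2.3), and*
$$NJ_N^p\to\eta I\,(u_+-u_-),\qquad NJ_N^e\to I\Big[\kappa(T_+-T_-)+\frac\eta2\big(|u_+|^2-|u_-|^2\big)\Big].$$
*Moreover, for each $k$, the marginals $\mu_N^{x,k}$ of $(v_{x+1},\dots,v_{x+k})$ satisfy*
$$\frac1N\sum_{x=0}^{N-k-1}\big\|\mu_N^{x,k}-\Gamma_{u(x/N),T(x/N)}^{\otimes k}\big\|_{TV}\to0 .$$

**Theorem 2.2.** *Let $u_\pm$ and $T_\pm>0$ be arbitrary, and let $(u,T)$ be a smooth solution of (2.2) on $[0,\tau_0]\times[0,1]$ with $T>0$. Suppose that the initial law has relative entropy $o(N)$ with respect to $\prod_x\Gamma_{u(0,x/N),T(0,x/N)}$. Then, for every $\tau\le\tau_0$, the laws at time $N^2\tau$ have the profile $(u,T)(\tau,\cdot)$.*

By a Galilean transformation and a change of units, we assume from now on that $u_+=0$ and $T_+=1$. The letters $C,c$ denote positive constants, independent of $N$, which may change from line to line.

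## 3. A new inequality

A *state* is a finite measure $\mu$ with a density $\rho(v_0,\dots,v_N)$. A law of the real particles is identified with its product with $\Gamma_+$ and $\Gamma_-$. We write
$$s_x=(1+|v_x|^2)^{1/2},\qquad m_b=(s_b^2+s_{b+1}^2)^{1/2},\qquad H=\sum_{x=1}^{N-1}s_x^2,\qquad\hat H=\sum_{x=0}^Ns_x^2 .$$
A collision on bond $b$ preserves $m_b$, and all collisions preserve $\hat H$.

Let $\mu W_b$ be the measure $\mu(dv)|g_b|\,dn$ on pairs $(v,v')$. The measure $dv\,|g_b|\,dn$ is symmetric under $v\leftrightarrow v'$. With $\rho'=\rho(v')$, the entropy production is
$$\sigma(\mu)=\sum_{b=0}^{N-1}\sigma_b,\qquad\sigma_b=\frac12\iint(\rho-\rho')(\log\rho-\log\rho')\,|g_b|\,dn\,dv .$$

A *form* is a family of antisymmetric functions $\omega_b(v,v')$. Since $(\rho-\rho')\log(\rho/\rho')\ge2(\rho-\rho')^2/(\rho+\rho')$, the Schwarz inequality gives
$$|\mu W_b(\omega_b)|^2\le\tfrac12\sigma_b\,\mu W_b(\omega_b^2).\tag{3.1}$$
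Taking $\omega_b=\nabla_bF/|g_b|$, we get
$$|\mu(F-\Pi_bF)|^2\le\sigma_b\,\mu(m_bQ^2)\qquad\text{whenever }|\nabla_bF|\le|g_b|\,Q(v).\tag{3.2}$$

We now use accumulated energy as a coordinate along the chain. Define $y_0>0$, a function of the configuration, by
$$y_b=y_0+\sum_{x=1}^bs_x^2,\qquad\sum_{b=0}^{N-1}\frac1{y_b}=3 .$$
Then $1/3\le y_0\le N/3$. Typically $y_0$ is of order $N$, and it is small when the chain is hot. Let $\bar y$ be the value of $y_0$ after $v_1$ has been replaced by $0$. Put
$$\mathcal V=\frac1{y_0}+s_1^3\min\Big(1,\frac{s_1^2}{\bar y}\Big)+\sum_{b=1}^{N-1}\frac{m_b^5}{y_{b+1}^2}.$$

**Lemma 3.1.** *There are absolute constants $C$ and $K\ge2$ such that the following holds. Let $\mu$ be a state with finite third moments, and let $\varrho\ge0$ satisfy $\mu(e^{|v_0|^2/3}/\bar y)\le6\mu(1/y_0)+\varrho$. Then*
$$\mu(\mathcal V)\le C\Big(\sigma(\mu)+\varrho+\mu\big(y_0^{-1}\mathbf 1_{y_N<Ky_0}\big)\Big).$$

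The macroscopic analogue is Hardy's inequality for $T^{3/4}$ in the coordinate $dy=T\,dr$. The Lemma bounds a quintic quantity without any bound on the total energy.

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,K]$ and to $0$ on $[2K,\infty)$. Split the steady state into a cool part and a hot part:
$$\mu^c=\chi(\hat H/N)\,\mu_N,\qquad\mu^h=\mu_N-\mu^c .$$
Since $\hat H$ is conserved, $\sigma(\mu_N)=\sigma(\mu^c)+\sigma(\mu^h)$. The next Lemma says that the current carried by the hot part is at most proportional to the entropy that this part produces.

**Lemma 3.2.** *For all $p_0,\dots,p_{N-1}\in\mathbb R^4$ with $|p_b|\le1$,*
$$\mu^h(1)+\Big|\sum_bp_b\cdot\mu^h(j_b)\Big|\le CN\sigma(\mu^h)+C\big(\sigma(\mu_N)+N^{-1}\big).$$

## 4. Outlook

Theorem 2.1 goes beyond linear response: the driving stays fixed as $N\to\infty$, and the limit is the exact nonlinear profile. It does not cover arbitrary driving. Smallness is used to absorb the constant in Lemma 3.2 and to make the relative entropy decrease. For large shear one would also need to know that (2.2) has no other recurrent solutions, and we have not proved this. Theorem 2.2 does show that every Couette flow persists for all finite macroscopic times.

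The stationary profile converges in probability and the mean currents converge. We do not claim convergence of the stationary mean energies. The reservoirs are infinite. Finally, the particles do not change position, so there is no pressure or convection. Adding free flight would be a much harder problem.

## 5. Proof of the key Lemmas

We use the following fact repeatedly. If $\mathsf e(v)>0$ is an affine function of $\xi(v)$, then $\mathsf e(v_b')$ is affine in $n$. It is therefore uniformly distributed on an interval centred at $\mathsf e^*=\frac12(\mathsf e(v_b)+\mathsf e(v_{b+1}))$ and contained in $(0,2\mathsf e^*)$. In particular,
$$\Pi_b(s_b^3s_{b+1}^2)\ge c\,m_b^5.\tag{5.1}$$
Also $|\nabla_b(s_b^3s_{b+1}^2)|\le C|g_b|m_b^4$ and $|\nabla_b(s_{b+1}^3-s_b^3)|\le C|g_b|m_b^2$.

### 5.1 Proof of Lemma 3.1

We first treat the boundary. We then bound a weighted fifth moment from above by moving a test site to the boundary, and from below by using the definition of $y_0$.

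**Claim 1.** *For every positive function $R$ of $v_2,\dots,v_N$,*
$$\mu\big(s_1^3\min(1,s_1^2/R)\big)\le C\sigma_0+C\mu\big(e^{|v_0|^2/3}/R\big).$$

*Proof.* Let $\Phi(t)=1+t-e^{-t}$. By convexity, $(\rho-\rho')\log(\rho/\rho')\ge\rho\Phi(t)+\rho'\Phi(-t)$ for every $t$. Hence $\sigma_0\ge\mu W_0(\Phi(\omega))$ for antisymmetric $\omega$. Take
$$\omega=\frac1{10}\int_{s_1'^2}^{s_1^2}\min(1,t/R)\,dt,$$
and put $f=\min(1,s_1^2/R)$ and $Q=s_0^5e^{|v_0|^2/10}$.

Since $s_1'^2-s_1^2\le|v_0|^2$, the negative part of $|g_0|\Phi(\omega)$ is at most $CQs_1f$. If $s_1\ge2s_0$, then $|g_0|\ge s_1/2$, and $s_1'^2\le\frac58s_1^2$ with probability at least $\frac12$. In that case the positive part has $n$-average at least $cs_1^3f$.

If $s_1^2\ge C'Q$ with $C'$ large, the positive part dominates. Otherwise both $s_1^3f$ and $Qs_1f$ are at most $CQ^{5/2}/R\le Ce^{|v_0|^2/3}/R$. In all cases
$$|g_0|\int\Phi(\omega)\,dn\ge cs_1^3f-Ce^{|v_0|^2/3}/R.\qquad\square$$

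**Claim 2.** *For $b\ge1$, redistributing $m_b^2$ between the sites $b$ and $b+1$ changes $y_0$ by at most a factor $2$, and $y_0$ decreases as $s_b$ increases. Moreover*
$$y_0\le\bar y,\qquad1/y_0\le4\min(1,s_1^2/\bar y).$$

*Proof.* Only one term of the sum defining $y_0$ changes. This term decreases with $s_b$ and is at most $1/y_0$. Halving $y_0$ increases the term with index $0$ by $1/y_0$, which gives the first statement. Monotonicity also gives $\bar y-s_1^2\le y_0\le\bar y$, and we have $y_0\ge1/3$. $\square$

For $K\ge2$, to be chosen, set
$$w(y)=\min\Big(\frac1{y_0y},\frac K{y^2}\Big),\qquad U=\sum_{b=1}^{N-1}m_b^5w(y_{b+1}),\qquad U'=\sum_{x=1}^Ns_x^5w(y_x).$$
Note that $w(y)\ge y^{-2}$ for $y\ge y_0$, and that $U'\le U+s_1^3/y_0$.

**Claim 3.** *With $C_1\ge1$ independent of $K$,*
$$\mu(U+U')\le C_1\log K\;\mu(1/y_0)+C_K(\sigma+\varrho).$$

*Proof.* By Claim 2, $w(y_{b+1})$ is within a factor $4$ of $\bar w=\Pi_bw(y_{b+1})$. Also $\bar wm_b^4\le4K$. Apply (3.2) to $\bar w\,s_b^3s_{b+1}^2$ and use (5.1):
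$$\mu(U)\le C\mu\Big(\sum_{x=2}^Ns_x^2w(y_x)\,s_{x-1}^3\Big)+C\sqrt{K\sigma\mu(U)}.$$
Let $\Omega_b=\sum_{x\ge b+2}s_x^2w(y_x)$. The sum on the right equals
$$\Omega_0s_1^3+\sum_{b\ge1}\Omega_b(s_{b+1}^3-s_b^3).$$
Since $\Omega_b\le\int_{y_{b+1}}^\infty w$, we have $\Omega_b\le K/y_{b+1}$ and $\Omega_0\le(1+\log K)/y_0$.

At fixed $m_b$, the quantity $\Omega_b$ depends on $s_b$ only through $y_0$, so it increases with $s_b$. Let $\Omega_b^*$ be its value at $s_b=s_{b+1}$. Then, pointwise,
$$\Omega_b(s_{b+1}^3-s_b^3)\le\Omega_b^*(s_{b+1}^3-s_b^3).$$
The factor $\Omega_b^*\le2K/y_{b+1}$ is constant on the collision sphere, so $\Pi_b$ annihilates the right side. By (3.2), these terms contribute at most $CK\sqrt{\sigma\mu(U)}$. Hence
$$\mu(U)\le C\log K\;\mu(s_1^3/y_0)+CK^2\sigma .$$
Claims 1 and 2 and the hypothesis give $\mu(s_1^3/y_0)\le C(\sigma+\varrho+\mu(1/y_0))$. $\square$

**Claim 4.** *If $y_N\ge Ky_0$, then $y_0U'\ge\frac M{12}(\log K-3M^2)$ for every $M\ge1$.*

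*Proof.* For each $x$ with $y_{x-1}<Ky_0$, let $l_x=\log\big(\min(y_x,Ky_0)/y_{x-1}\big)$. These numbers sum to $\log K$, and $l_x\le s_x^2/y_{x-1}$. The sites with $s_x\le M$ therefore contribute at most $3M^2$.

Now let $s_x>M$. If $s_x^2\le y_{x-1}$, then $w(y_x)\ge1/(4y_0y_{x-1})$, and so $y_0s_x^5w(y_x)\ge M^3l_x/4$. Otherwise $s_x^4\ge y_x^2/4$, and
$$y_0s_x^5w(y_x)\ge\tfrac14y_0s_x\min(y_x/y_0,K)\ge Ml_x/12.\qquad\square$$

Choose $M=48C_1$ and $\log K=6M^2$. Claims 3 and 4 give
$$2\mu\big(y_0^{-1}\mathbf 1_{y_N\ge Ky_0}\big)\le\mu(1/y_0)+C(\sigma+\varrho).$$
This bounds $\mu(1/y_0)$ as required. Claims 1 and 3 then bound the other terms of $\mathcal V$. $\blacksquare$

### 5.2 Proof of Lemma 3.2

Apply Lemma 3.1 to $\mu_N$. We may take $\varrho=0$, because $v_0$ is independent of $\bar y$ and $\Gamma_+(e^{|v|^2/3})=3^{3/2}<6$. Since $y_N\ge N$, we get
$$\mu_N(1/y_0)\le C(\sigma(\mu_N)+1/N).$$

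Next apply it to $\mu^h$. We have
$$0\le\chi(H/N)-\chi(\hat H/N)\le C(s_0^2+s_N^2)/N,\tag{5.2}$$
so we may take $\varrho=C\mu_N(1/y_0)/N$. On the support of $\mu^h$, the event $y_N<Ky_0$ forces $s_0^2\ge N$, which has exponentially small probability. Therefore
$$\mu^h\big(\mathcal V+e^{|v_0|^2/3}/\bar y\big)\le C\sigma(\mu^h)+\frac CN\Big(\sigma(\mu_N)+\frac1N\Big).\tag{5.3}$$
As $y_0\le N$, this proves the bound on $\mu^h(1)$.

By linearity it remains to bound $\frac1N\sum_b\alpha_b\,\mu^h(L_b\mathsf e_{b+1})$ by a multiple of the right side of (5.3), where
$$\tfrac12\le\alpha_b\le2,\qquad\sum_b\alpha_b=N,\qquad\mathsf e_x=s_x^2+\beta\cdot v_x,\qquad|\beta|\le1 .$$
Note that $\frac12s_x^2\le\mathsf e_x\le\frac32s_x^2$.

Let $K'=1+3K$. Let $\phi$ be the concave $C^1$ function with $\phi(t)=t$ on $[1,K']$, $\phi'(t)=1/t$ for $t\le1$, and $\phi'(t)=K'/t$ for $t\ge K'$. With $k_b=\mathsf e_1+\dots+\mathsf e_b$ and $k_0=0$, define
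$$\Psi=\max_{\gamma>0}\Big[\sum_{b=0}^{N-1}\alpha_b\,\phi\Big(\frac{\gamma+k_b}N\Big)-\gamma\Big],\qquad\Psi_0=\frac1N\sum_b\alpha_bk_b .$$
If $H\le2KN$, then $\gamma=N$ is a maximizer and $\Psi=\Psi_0$. Thus $\mu^c(L_b(\Psi-\Psi_0))=0$ for every $b$. Stationarity of $\mu_N$ then gives $\sum_b\mu^h(L_b(\Psi-\Psi_0))=0$, that is,
$$\frac1N\sum_b\alpha_b\,\mu^h(L_b\mathsf e_{b+1})=\mu^h\big(L_0(\mathsf e_1-\Psi)\big)-\sum_{b\ge1}\mu^h(L_b\Psi).\tag{5.4}$$

At a maximizer $\gamma$, the numbers $\varpi_b=\frac{\alpha_b}N\phi'\big(\frac{\gamma+k_b}N\big)$ sum to $1$, and $\partial\Psi/\partial k_b=\varpi_b$. Since $\phi'(t)\ge1/t$, we have $\sum_b(\gamma+k_b)^{-1}\le2$, which implies $\gamma\ge y_0$. Since $\phi'(t)\le K'/t$, it follows that $0\le\varpi_b\le C/y_b$.

*Bond $0$.* The derivative of $\mathsf e_1-\Psi$ with respect to $\mathsf e_1$ is $\varpi_0$. By Claim 2,
$$|L_0(\mathsf e_1-\Psi)|\le Cm_0^3\min(1,m_0^2/\bar y)\le C\mathcal V+Cs_0^5/\bar y .$$

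*Bonds $b\ge1$.* On a collision sphere, $\Psi$ is a function of $\mathsf e_b$. Its derivative is at most $C/(y^*+\mathsf e_b)$, where $y^*$ is the minimum of $y_{b-1}$ on the sphere. Write $\mathsf e_b=\mathsf e^*(1+t)$ and $q=\mathsf e^*/(y^*+\mathsf e^*)$. Then $q\le\min(1,Cm_b^2/y_{b+1})$ by Claim 2, and
$$\big|\Psi-\Psi|_{t=0}\big|\le C|\log(1+qt)|\le Cq\,|\log(1-|t|)| .$$
The variable $t$ is uniform on a symmetric subinterval of $(-1,1)$. Hence $\log\Pi_be^{\pm c(\Psi-\Pi_b\Psi)}\le Cq^2$ for a small constant $c$.

Apply the entropy inequality on each sphere. By Jensen's inequality, the entropy of $\rho$ on a sphere is at most $\frac12\iint(\rho-\rho')\log(\rho/\rho')$. We obtain
$$|\mu^h(L_b\Psi)|\le C\sigma_b(\mu^h)+C\mu^h(m_b^5/y_{b+1}^2).$$
Insert both estimates in (5.4) and use (5.3). $\blacksquare$

## 6. Proof of Theorems 2.1 and 2.2

### 6.1 The setting

**Parameters.** Write $\Gamma_{u,T}=\Gamma_\lambda\propto e^{\lambda\cdot\xi}$, where $\lambda=(u/T,-1/T)$. Let $\bar\xi(\lambda)$ and $\mathsf C(\lambda)$ be the mean and covariance of $\xi$. For $a=(a_p,a_e)\in\mathbb R^3\times\mathbb R$ put
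$$A_\lambda a=\big(\sqrt T(a_p+a_eu),\,Ta_e\big).$$
Then $a\cdot\xi(u+\sqrt Tw)=A_\lambda a\cdot\xi(w)+\text{const}$. Let $\mathsf C^0=\operatorname{diag}(1,1,1,\frac32)$ and $\mathsf K^0=\operatorname{diag}(\eta,\eta,\eta,\kappa)$. We have $\mathsf C=A_\lambda^{\top}\mathsf C^0A_\lambda$, and we define $\mathsf K=\sqrt TA_\lambda^{\top}\mathsf K^0A_\lambda$. Equation (2.2) becomes
$$\mathsf C(\lambda)\,\partial_\tau\lambda=\partial_r\big(\mathsf K(\lambda)\,\partial_r\lambda\big).\tag{6.1}$$

Fix a smooth solution and a time. Put
$$\lambda_x=\lambda(x/N),\qquad z_x=\xi_x-\bar\xi(\lambda_x),\qquad p_b=N(\lambda_{b+1}-\lambda_b),\qquad\Delta=\sup|\partial_r\lambda| .$$
Constants may now depend on the solution. They are uniform over the Couette flows (2.3) with small driving.

**Correctors.** Let $\zeta_b=2\pi_b/|g_b|$, so that $\mu W_b(\zeta_b)=\mu(\xi_b-\xi_{b+1})$. We have $|\pi_b|\le Cm_b^2$ and $|\zeta_b|\le Cm_b$. Let $\nu_\ell$ be the uniform measure on
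$$\Big\{w\in(\mathbb R^3)^\ell:\ \sum w_x=0,\ \sum|w_x|^2=3\ell\Big\},$$
and put $\langle\omega,\omega'\rangle_\ell=\frac1{2\ell}\sum_{b=1}^{\ell-1}\nu_\ell W_b(\omega_b\omega_b')$. Let $D_i=\mathsf K^0_{ii}/\mathsf C^0_{ii}$. The following is proved in Appendix B.

**Lemma 6.1.** *(i) For each $\ell$, $\operatorname{Var}_{\nu_\ell}F\le C_\ell\|\nabla F\|_\ell^2$.*

*(ii) For each $\varepsilon\in(0,1)$ there are smooth, compactly supported local functions $f^1,\dots,f^4$ with the following property. Let $G^i_\ell$ be the sum of the translates of $f^i$ that depend only on $w_2,\dots,w_{\ell-1}$, and let $\omega^i=\pi^i+\nabla G_\ell^i$. Then, for all large $\ell$ and all $F$,*
$$|\langle\omega^i-D_i\zeta^i,\nabla F\rangle_\ell|\le2\varepsilon\|\nabla F\|_\ell .$$
*Moreover $\langle\omega^i,\omega^k\rangle_\ell$ and $\langle\omega^i,\pi^k\rangle_\ell$ equal $\mathsf K^0_{ik}+O(\varepsilon)$, and $\langle\omega^i,\zeta^k\rangle_\ell=\mathsf C^0_{ik}+O(\varepsilon)$.*

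We choose $\varepsilon$ small, then the $f^i$, then $\ell\ge1/\varepsilon$ large, and finally let $N\to\infty$. Constants $C$ and $O(\cdot)$ do not depend on these choices. Constants $C_f$ may depend on the $f^i$, and $C_\ell$ also on $\ell$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in the state and in time.

**Blocks.** Divide the real sites into blocks $B$ of $\ell$ or $\ell+1$ sites; we write $\ell$ for either length. Put $\operatorname{Av}=\frac1N\sum_B|B|$. A bond that does not lie inside a block is a *junction*. This includes the bonds $0$ and $N-1$.

Let $z_B$ be the average of $z_x$ over $B$. Let $\lambda_B$ and $a_B$ be the values of $\lambda$ and $\partial_r\lambda$ at the first site of $B$. Let $u_B,T_B$ be the empirical mean velocity and temperature of $B$, and let $\hat\lambda_B$ be the corresponding parameter. Then $w=(v-u_B)/\sqrt{T_B}$ lies on the sphere carrying $\nu_\ell$.

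Fix $r_0$ so small that $|z_B|\le r_0$ confines $\hat\lambda_B$ to a compact set of parameters. Let $\psi_B\in[0,1]$ be a smooth function of $z_B$, equal to $1$ for $|z_B|\le r_0/2$ and to $0$ for $|z_B|\ge r_0$. Define
$$G=\sum_B\psi_B\sum_i(A_{\hat\lambda_B}a_B)_i\,G^i_\ell(w),\qquad\bar\omega_b=\psi_B\sum_i(A_{\hat\lambda_B}a_B)_i\,\omega_b^i(w)\quad(b\subset B),$$
and let $\bar\omega_b=0$ on junctions. Inside a block, $\bar\omega_b=\psi_Ba_B\cdot\pi_b+\nabla_bG$. A collision at a junction changes $G$ only through block averages. Hence
$$|G|+|\partial_\tau G|\le C_fN,\qquad|\nabla_bG|\le C_f\min(\ell,m_b^2)\ \text{ on junctions.}\tag{6.2}$$

**Functionals.** In the rest of this subsection and in the next, $\mu$ is either $\mu^c$, or the product of a sub-probability density with $\Gamma_+$ and $\Gamma_-$. In the first case, (5.2) shows that $v_0$ and $v_N$ can still be integrated out against bounded functions of the real sites, with an error $O(1/N)$.

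Set $\Sigma=N\sigma(\mu)$ and $X=1+\Sigma+\frac1N\sum_{x=0}^N\mu(s_x^5)$, and assume $X<\infty$. For forms define
$$\mathcal J(\omega)=\sum_b\mu W_b(\omega_b),\qquad(\omega,\omega')_\mu=\frac1{2N}\sum_b\mu W_b(\omega_b\omega_b').$$
The *remainder* $\mathcal R$ and the *excess entropy production* $e$ are
$$\mathcal R(\omega)=\mathcal J(\omega)+(\omega,\bar\omega)_\mu,\qquad e=\Sigma+2\mathcal J(\bar\omega)+\|\bar\omega\|_\mu^2 .$$
By (3.1), $\Sigma+2\mathcal J(\omega)+\|\omega\|_\mu^2\ge0$ for every form. Applying this to $\bar\omega+t\omega$, and using (3.1) once more, we find
$$e\ge0,\qquad|\mathcal R(\omega)|\le\sqrt e\,\|\omega\|_\mu,\qquad|\sqrt\Sigma-\sqrt e|\le\|\bar\omega\|_\mu.\tag{6.3}$$
The distance from the profile, and the fifth moment in atypical blocks, are measured by
$$\mathsf D=\operatorname{Av}\frac{|z_B|^2}{1+|z_B|},\qquad\mathsf d=\mu(\mathsf D),\qquad\mathsf t=\frac1N\sum_B\sum_{x\in B}\mu\big((1-\psi_B)s_x^5\big).$$

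**Local equilibrium.** Condition $\mu$ on $z_B$ and on the velocities outside $B$. Let $\varphi^2$ be the conditional density of $w$ with respect to $\nu_\ell$. Since $(\rho-\rho')\log(\rho/\rho')\ge4(\sqrt\rho-\sqrt{\rho'})^2$,
$$4\ell\,\mu\big(\sqrt{T_B}\,\|\nabla\varphi\|_\ell^2\big)\le\sum_{b\subset B}\sigma_b.\tag{6.4}$$
Lemma 6.1(i) then gives
$$\operatorname{Av}\mu\big(\mathbf 1_{\psi_B>0}\|\varphi^2-1\|_{L^1(\nu_\ell)}\big)\le C_\ell\sqrt\Sigma/N.\tag{6.5}$$

Velocities are bounded by $C_\ell$ in a block with $\psi_B>0$. In such blocks we may therefore replace functions by their $\nu_\ell$-averages, with a total error $o(1)X$. For weights $Y_B\in[0,1]$ that are functions of the block averages, this gives
$$\begin{aligned}\frac1N\sum_B\sum_{x\in B}\mu(Y_Bs_x^5)&\le\mathsf t+C\operatorname{Av}\mu(Y_B)+o(1)X,\\ \frac1N\sum_B\sum_{b\subset B}\mu W_b(Y_Bm_b^2|\bar\omega_b|)&\le C\Delta\operatorname{Av}\mu(Y_B)+o(1)X.\end{aligned}\tag{6.6}$$
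For bounded $\mathbb R^4$-valued weights, Lemma 6.1(ii) gives, up to errors $O(\varepsilon X)$,
$$\begin{aligned}(Y\cdot\pi,\bar\omega)_\mu&=\operatorname{Av}\mu\big(\psi_BY_B\cdot\mathsf K(\hat\lambda_B)a_B\big),\\ (Y\cdot\zeta,\bar\omega)_\mu&=\operatorname{Av}\mu\big(\psi_BY_B\cdot\mathsf C(\hat\lambda_B)a_B\big),\\ \|\bar\omega\|_\mu^2&=\operatorname{Av}\mu\big(\psi_B^2a_B\cdot\mathsf K(\hat\lambda_B)a_B\big).\end{aligned}\tag{6.7}$$
In particular, by (6.3) and (6.6),
$$e\le CX,\qquad X\le C(1+e+\mathsf t).\tag{6.8}$$

**Junctions.** Let $\phi_x=s_x^3\min(s_x^2,\ell)$. By (3.2), $|\mu(\phi_b-\phi_{b+1})|\le C\ell\sqrt{\sigma_b\mu(m_b^5)}$. Comparing the end sites of each block with the block average, we get
$$\mathsf b:=\frac1N\sum_{b\text{ junction}}\mu\big(m_b^3\min(m_b^2,\ell)\big)\le\big(C/\ell+o(1)\big)X .$$
We take $\ell$ so large that $C_f\mathsf b\le\varepsilon^2X$ for each constant $C_f$ that occurs below.

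### 6.2 Estimating the entropy production

The rate of change of the corrected relative entropy will be
$$\mathcal P=-\Sigma-\mathcal J(p\cdot\pi+\nabla G)-\frac1N\sum_x\partial_\tau\lambda_x\cdot\mu(z_x).$$

**Lemma 6.2.** *Let $\delta>0$ and $\mathsf x=\mu(\hat H^6\mathbf 1_{\mathsf D>\delta})$. For large $N$, with $C$ independent of $\delta$,*

(a) $\ \mathsf t\le C\mathsf d+C(\delta+\delta^2)e+C\varepsilon X+\mathsf x$;

(b) $\ \mathcal P\le-\frac12e+C\Delta^2(\mathsf d+\mathsf t)+C\varepsilon X$;

(c) $\ \mathsf d\le C\sqrt{e(\mathsf d+\mathsf t)}+C\Delta\mathsf d+C\varepsilon X$.

*Proof of (a).* We repeat the argument of Claim 3 with different weights. Let $B(x)$ be the block containing $x$. With sums over real sites, put
$$Z=\frac1N\sum_x(1-\psi_{B(x)})s_x^2,\qquad\Omega_b=\frac1N\sum_{x\ge b+2}(1-\psi_{B(x)})s_x^2 .$$
Then $\Omega_b\le Z\le C\mathsf D$, and $Z$ is a function of the block averages.

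For $b\subset B$ let $F_b=\frac1N(1-\psi_B)s_b^3s_{b+1}^2$. By (5.1), $\mathsf t\le C\sum_b\mu(\Pi_bF_b)$. Also
$$\sum_bF_b\le Zs_0^3+\sum_{b\ge0}\Omega_b(s_{b+1}^3-s_b^3).$$
Inside a block, $\Omega_b$ is constant on the collision sphere of $b$. At a junction, only the weight $\psi_B$ of the block to the right can change. It changes by at most $C\min(1,m_b^2/\ell)$, and only if the other sites of $B$ have energy at most $C\ell$. We may thus replace $\Omega_b$ by its minimum $\Omega_b^*$ on the sphere, at a total cost $C\mathsf b$. Consequently
$$\mathsf t\le C\big(\mu(Zs_0^3)+|\mathcal J(\omega)|+\mathsf b\big),\qquad\omega_b=\frac{\nabla_b\big[F_b-\Omega_b^*(s_{b+1}^3-s_b^3)\big]}{|g_b|},$$
where $F_b=0$ on junctions.

We have $|\omega_b|\le CZm_b^2$ and $\mu(Zs_0^3)\le C\mathsf d+o(1)$. On $\{\mathsf D\le\delta\}$ we use (6.6). On the complement we use $\hat H\ge N$. This gives
$$\|\omega\|_\mu^2\le C(\delta^2\mathsf t+\delta\mathsf d)+o(1)(X+\mathsf x),\qquad|(\omega,\bar\omega)_\mu|\le C\mathsf d+o(1)(X+\mathsf x).$$
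Now (6.3) and Young's inequality give (a).

*An identity for (b) and (c).* Let $Y_b\in\mathbb R^4$ be bounded and constant on the collision sphere of $b$. Suppose that $Y_b=Y_B+O(\ell/N)$ for $b\subset B$, where $Y_B$ is a function of the block averages. Since $\partial_r\bar\xi(\lambda)=\mathsf C(\lambda)\partial_r\lambda$, formula (6.7) yields
$$\mathcal R(Y\cdot\zeta)=\sum_b\mu\big(Y_b\cdot(z_b-z_{b+1})\big)+\operatorname{Av}\mu\Big(Y_B\cdot\big[\psi_B\mathsf C(\hat\lambda_B)-\mathsf C(\lambda_B)\big]a_B\Big)+O(\varepsilon X).\tag{6.9}$$

*Proof of (b).* Put $\omega'=p\cdot\pi+\nabla G-\bar\omega$. By the definitions,
$$-\Sigma-\mathcal J(p\cdot\pi+\nabla G)=-e+\mathcal R(\bar\omega)-\mathcal R(\omega')+(\omega',\bar\omega)_\mu.\tag{6.10}$$
Inside a block, $\omega'_b=[(1-\psi_B)a_B+O(\ell/N)]\cdot\pi_b$. On junctions we use (6.2) and the bound $s_x^5\le(1-\psi_{B(x)})s_x^5+C\phi_x$. Together with (6.6), this gives
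$$\|\omega'\|_\mu^2\le C\Delta^2\mathsf t+C\varepsilon^2X,\qquad|(\omega',\bar\omega)_\mu|\le C\Delta^2\mathsf d+o(1)X.\tag{6.11}$$

We compute $\mathcal R(\bar\omega)$ in three steps. Let
$$q=\mathsf C(\lambda)^{-1}\mathsf K(\lambda)\partial_r\lambda,\qquad q_b=q(b/N).$$
Let $\hat q_b=\psi_B\mathsf C(\hat\lambda_B)^{-1}\mathsf K(\hat\lambda_B)a_B$ for $b\subset B$, and $\hat q_b=0$ on junctions.

First, inside a block,
$$\bar\omega-\hat q\cdot\zeta=\psi_B\sum_i(A_{\hat\lambda_B}a_B)_i\,(\omega^i-D_i\zeta^i)(w).$$
On the sphere, the function $V=\sum_b|g_b|\int(\omega_b^i-D_i\zeta_b^i)\,dn$ is bounded by $C_\ell$ and satisfies $\nu_\ell(VF)=-\ell\langle\omega^i-D_i\zeta^i,\nabla F\rangle_\ell$. Expand $\varphi$ around its mean and use both parts of Lemma 6.1:
$$|\nu_\ell(V\varphi^2)|\le4\varepsilon\ell\|\nabla\varphi\|_\ell+C_\ell\|\nabla\varphi\|_\ell^2 .$$
Summing over blocks with (6.4), we get
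$$|\mathcal J(\bar\omega-\hat q\cdot\zeta)|\le C\varepsilon\sqrt\Sigma+C_\ell\Sigma/N .$$
By (6.7), $(\bar\omega-\hat q\cdot\zeta,\bar\omega)_\mu=O(\varepsilon X)$. Hence $\mathcal R(\bar\omega)=\mathcal R(\hat q\cdot\zeta)+O(\varepsilon X)$.

Second, $|\hat q_b-q_b|\le C\Delta\min(1,|z_B|)+o(1)$ inside blocks. By (6.6) and the bound on $\mathsf b$,
$$\|(\hat q-q)\cdot\zeta\|_\mu^2\le C\Delta^2(\mathsf d+\mathsf t)+C\varepsilon^2X.\tag{6.12}$$

Third, apply (6.9) with $Y=q$ and sum by parts. The boundary terms are $O(1/N)$, because $\lambda_0$ and $\lambda_N$ are the parameters of the thermostats. The matrix $\mathsf C$ is a Hessian, so its derivative is a symmetric tensor. Taylor's formula therefore gives
$$q\cdot\big[\psi_B\mathsf C(\hat\lambda_B)-\mathsf C(\lambda_B)\big]a_B=z_B\cdot\mathsf C^{-1}(\partial_r\mathsf C)\,q+O\Big(\frac{\Delta^2|z_B|^2}{1+|z_B|}\Big)+o(1).$$
By (6.1), $\partial_rq+\mathsf C^{-1}(\partial_r\mathsf C)q=\partial_\tau\lambda$. Thus
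$$\mathcal R(q\cdot\zeta)=\frac1N\sum_x\partial_\tau\lambda_x\cdot\mu(z_x)+O(\Delta^2\mathsf d+\varepsilon X).$$
The first term cancels the last term of $\mathcal P$. Now (b) follows from (6.3) and (6.10)–(6.12).

*Proof of (c).* Let
$$Y_b=\frac1N\sum_{b<x<N}\frac{z_{B(x)}}{1+|z_{B(x)}|}.$$
Then $|Y_b|^2\le\min(1,\mathsf D)$, and
$$\mathsf D=Y_0\cdot z_0+\sum_bY_b\cdot(z_{b+1}-z_b).$$
The first term has mean $O(1/N)$. On the collision sphere of a junction, $Y_b$ oscillates by at most $C\min(\ell,m_b^2)/N$. We replace it there by $\Pi_bY_b$, at a total cost $C\mathsf b$.

Now apply (6.9). Its middle term is at most $C\Delta\mathsf d$ in absolute value, by the Schwarz inequality. By (6.6), $\|Y\cdot\zeta\|_\mu^2\le C(\mathsf d+\mathsf t)+o(1)X$. Then (6.3) gives (c). $\blacksquare$

### 6.3 The steady state

We prove Theorem 2.1. Let $\lambda$ be the Couette flow, so that $\Delta\le C\Delta_0$. The functionals of Section 6.1 now refer to $\mu^c$. Put $\Sigma^h=N\sigma(\mu^h)$.

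On the support of $\mu^c$, $\mathsf D$ is bounded by an absolute constant. We take this constant as $\delta$, so that $\mathsf x=0$. For small $\Delta_0$ and $\varepsilon$, Lemma 6.2(a),(c) and (6.8) give
$$\mathsf d+\mathsf t\le C(e+\varepsilon),\qquad X\le C(1+e).\tag{6.13}$$

Next we show that the corrector does not contribute:
$$\mathcal J(\nabla G)=o(1)(X+\Sigma^h).\tag{6.14}$$
Let $F=\chi(\hat H/N)G$, and let $\bar F$ be its average over $v_0$ and $v_N$. Since $\hat H$ is conserved and $\mu_N(\mathcal L\bar F)=0$,
$$\mathcal J(\nabla G)=\sum_b\mu_N\big(L_b(F-\bar F)\big).$$
Only the bonds $0$ and $N-1$ contribute. For $b=0$, integrate out $v_N$. By (5.2) and (6.2), what remains is a form bounded by $C_fm_0^2$.

Let $R=N^{1/5}$. By (3.1), the region $m_0^2\le R$ contributes at most $C_fR^{5/4}\sqrt{\sigma(\mu_N)}$. By Claim 1, its complement contributes at most $C_f(\sigma(\mu_N)+1/R)$. The other end is treated in the same way, since $T_-<3/2$. As $N\sigma(\mu_N)=\Sigma+\Sigma^h$, this proves (6.14).

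The stationary entropy balance (A.2) can be written as
$$0=\mathcal P+\mathcal J(\nabla G)-\Sigma^h-\sum_bp_b\cdot\mu^h(j_b).$$
By Lemmas 3.2 and 6.2(b), together with (6.13) and (6.14),
$$0\le-\big(\tfrac12-C\Delta^2-C\varepsilon\big)e-\big(1-C\Delta-o(1)\big)\Sigma^h+C\varepsilon .$$
The constants do not depend on $\varepsilon$, $\ell$ or $N$. We can therefore fix $\Delta_0$ so that, for all small $\varepsilon$ and large $N$,
$$e+\Sigma^h+\mathsf d+\mathsf t+\mu^h(1)\le C\varepsilon,\qquad X\le C .$$

The bounds on $\mathsf d$ and $\mu^h(1)$ give convergence of the profile. The marginals of $\nu_\ell$ on a fixed number of sites converge in total variation to Gaussians. With (6.5), this gives the statement on local equilibrium. Finally, for a unit vector $q\in\mathbb R^4$, Lemma 3.2, (6.3) and (6.7) give
$$Nq\cdot(J_N^p,J_N^e)=\mathcal R(q\cdot\pi)-(q\cdot\pi,\bar\omega)_\mu+O(\varepsilon)=-q\cdot\int_0^1\mathsf K(\lambda)\,\partial_r\lambda\,dr+O(\sqrt\varepsilon).$$
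Here $\mathsf K\,\partial_r\lambda=\sqrt T\,\partial_r\big(\eta u,\ \kappa T+\frac\eta2|u|^2\big)$, and $\sqrt T\,\partial_r=I\,\partial_y$ along (2.3). Letting $N\to\infty$ and then $\varepsilon\to0$ concludes the proof. $\blacksquare$

### 6.4 The time-dependent problem

We prove Theorem 2.2. Now $\Delta$ is arbitrary, so we take $\delta$ small instead. By Lemma 6.2(a),(b) and (6.8), there is $\delta>0$, depending only on the solution, such that
$$\mathcal P\le C(\mathsf d+\varepsilon+\mathsf x).\tag{6.15}$$

To control $\mathsf x$, we kill the process at rate $\mathsf k=H^6\mathbf 1_{\mathsf D>\delta}$. Let $\mu$ be the law of the surviving process at time $N^2\tau$, and let $\mathsf m$ be the lost mass. Then $\partial_\tau\mathsf m=N^2\mu(\mathsf k)$ and $\mathsf x\le C\mu(\mathsf k)$. In particular, all the moments used above are integrable in time.

Let $F$ be the density of $\mu$ with respect to $\nu_\lambda=\prod_x\Gamma_{\lambda_x}$, and put $\mathcal H=\nu_\lambda(F\log F-F+1)$. Bernstein's inequality, applied in each block, gives $\nu_\lambda(e^{c_0N\mathsf D})\le e^{CN/\ell}$ for some $c_0>0$. By the entropy inequality and Markov's inequality, for large $\ell$ and $N$,
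$$\mathsf d\le C(\mathcal H/N+\varepsilon),\qquad\nu_\lambda(\mathsf k)\le e^{-2\gamma N},\qquad\gamma=c_0\delta/10 .$$
Since $-F\log F\le-\gamma NF+e^{\gamma N}$, the balance (A.1) and (6.2) imply
$$\frac d{d\tau}\Big[\frac{\mathcal H}N-\frac{\mu(G)}{N^2}\Big]\le\mathcal P-(\gamma N^2-C_fN)\,\mu(\mathsf k)+o(1).$$
Insert (6.15), and note that $\mu(G)/N^2=o(1)$. Gronwall's lemma gives
$$\mathcal H/N+\tfrac\gamma2\mathsf m\le C\varepsilon+o(1)\qquad(\tau\le\tau_0).$$

The law of the process without killing exceeds $\mu$ by a measure of mass $\mathsf m$. Under that law, $\min(1,\mathsf D)$ therefore has mean at most $C\varepsilon+o(1)$. As $\varepsilon$ is arbitrary, the Theorem follows. $\blacksquare$

## Appendix A. Basic properties of the evolution

**Existence.** The energy current satisfies $j_b^e\le C|v_b|^3-c|v_{b+1}|^3$ and $-j^e_{N-1}\le C|v_N|^3$. For small $\alpha>0$, the function $V=\sum_{b=0}^{N-2}\alpha^b\sum_{b<x<N}|v_x|^2$ therefore obeys
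$$\mathcal LV\le C-c_N\sum_{x=1}^{N-1}|v_x|^3 .$$
Hence the process is non-explosive and Feller. The Krylov–Bogoliubov argument gives a steady state with finite third moments.

**Uniqueness.** Fix an initial point $v$. Fix also a target $w$ whose entries differ from all entries of $v$. A collision with $n=-g_b/|g_b|$ exchanges the two velocities. Using such collisions, inject $w_{N-1}$ through bond $0$ and move it to site $N-1$, then inject $w_{N-2}$, and so on.

Near this path, the final configuration is a smooth function of the virtual velocities and the directions $n$. Its differential is onto, because $w$ can be varied freely. So the law at time $1$ dominates a positive multiple of Lebesgue measure near $w$. This holds for every $v$ and almost every $w$, so the steady state is unique. Its absolutely continuous part is nonzero and invariant, and is therefore the whole measure.

**Entropy balance.** In the notation of Section 6.4, with $t=N^2\tau$,
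$$\frac{d\mathcal H}{dt}=-\sigma(\mu)-\frac1N\sum_bp_b\cdot\mu(j_b)-\sum_x\partial_t\lambda_x\cdot\mu(z_x)-\mu(\mathsf k\log F).\tag{A.1}$$
This comes from the identity $\nabla_b\log F=\nabla_b\log\rho-p_b\cdot\pi_b/N$.

To justify it, replace $F\log F-F+1$ by the Lipschitz function that vanishes at $1$ and has derivative $l_k(F)=\max(-k,\min(\log F,k))$. The density is absolutely continuous in time with values in $L^1$, so the chain rule applies. As $k\to\infty$, the positive and negative parts of $\nabla_bl_k(F)$ increase to those of $\nabla_b\log F$. The positive part is at most $\rho'/\rho+Cm_b^2$, which is integrable against $\mu W_b\,dt$. Similarly $-\mathsf kF\,l_k(F)\le\mathsf k$. Monotone and dominated convergence give the integrated form of (A.1), with every term finite.

The same argument, applied to $\mu_N(\mathcal L\,l_k(F))=0$, gives
$$N\sigma(\mu_N)+\sum_bp_b\cdot\mu_N(j_b)=0.\tag{A.2}$$

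## Appendix B. Equilibrium correctors

We use three known results.

1. The Kac model with constant rates and uniform $n$ has a uniform spectral gap [CCL, CGL]: for all $\ell\ge2$ and $F\in L^2(\nu_\ell)$,
$$\operatorname{Var}_{\nu_\ell}F\le\frac C\ell\sum_{i<k}\nu_\ell\big((F-\Pi_{ik}F)^2\big),\tag{B.1}$$
where $\Pi_{ik}$ averages over the collisions of particles $i$ and $k$.
2. The gain part of the linearized hard-sphere operator is bounded [CIP, Ch. 7]: $\nu(|g_0|(\Pi_0\phi)^2)\le C\nu(\phi^2)$ for $\phi=\phi(v_0)$.
3. Square-integrable collision invariants are affine functions of $\xi$ [CIP, Ch. 3].

### B.1 Proof of Lemma 6.1(i)

Suppose that $\nu_\ell(F_k)=0$, $\nu_\ell(F_k^2)=1$ and $\|\nabla F_k\|_\ell\to0$. Let $P$ be a weak limit of $F_k^2\nu_\ell$. Then $|g_b|P$ is invariant under $\Pi_b$. Hence, $P$-almost surely, $g_b\ne0$ implies that the neighbouring differences are nonzero. Some $g_b$ is always nonzero on the sphere, so almost surely all of them are.

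The exchange of $v_b$ and $v_{b+1}$ fixes $\Pi_bF$. Writing permutations as products of such exchanges, we get from (B.1)
$$1\le C_\ell\sum_b\nu_\ell\big((F_k-\Pi_bF_k)^2\big).$$
In the limit, $1\le C_\ell\sum_bP(|g_b|\le\delta)$ for every $\delta>0$. This is a contradiction. $\square$

### B.2 Limits of averaged gradients

Let $\mathscr H$ be the space of antisymmetric functions in $L^2(\frac12\nu W_0)$. For a local function $F$ put
$$\partial_bF=\nabla_0\theta_{-b}F,\qquad dF=\sum_b\partial_bF .$$
Let $\mathscr C_0$ be the closure of the forms $df$ with $f$ as in (2.1). It contains $dF$ for every bounded local $F$. Let $\mathscr C=\mathscr C_0+\operatorname{span}\{\pi_0^i\}$. The following is a version of Varadhan's theorem on closed forms [V].

**Lemma B.1.** *Let $F=F_\ell$ be bounded functions of $v_1,\dots,v_\ell$ with $\sum_{b=1}^{\ell-1}\|\partial_bF\|^2\le\ell$. Then every weak limit point of $\ell^{-1}\sum_{b=1}^{\ell-1}\partial_bF$, as $\ell\to\infty$, lies in $\mathscr C$.*

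*Proof. Step 1: a variance bound.* The rates vanish when neighbours have equal velocities. We get around this by using the last two particles as a mobile pair. Similar devices appear in [GLT, S1].

Let $I$ be a window of three or four sites, and let $\Pi_I$ be the average at fixed momentum and energy in $I$. Lemma 6.1(i) and scaling give
$$\nu\big(\sqrt{T_I}(F-\Pi_IF)^2\big)\le C\sum_{b\subset I}\|\partial_bF\|^2.\tag{B.2}$$

Let $i<k\le\ell-2$. Move the pair to the left until it meets particle $k$, and then move all three until they meet particle $i$. Each step permutes a window containing the pair. In this window, the relative speed of the pair is at most $C\sqrt{T_I}$. Each bond lies in a bounded number of the windows. Averaging over the last window produces a function invariant under $\Pi_{ik}$. Thus (B.2) and the Schwarz inequality give
$$\nu\big(|g_{\ell-1}|(F-\Pi_{ik}F)^2\big)\le C\ell^2 .$$

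Now average $F$ over $v_{\ell-1},v_\ell$, and subtract the conditional mean given $\sum_{x\le\ell-2}\xi_x$. Call the result $\tilde F$. Since $\nu(|g_{\ell-1}|^{-1})<\infty$, the last bound and (B.1) give $\nu(\tilde F^2)\le C\ell^3$.

*Step 2: cutting off.* Let $F_{h,k}$ be the conditional expectation of $\tilde F$ given $v_h,\dots,v_k$. For $h\le b<k$, the form $\partial_bF_{h,k}$ is a conditional expectation of $\partial_bF$.

Fix a small $\delta>0$. By orthogonality of martingale increments, there is $k\in[(1-2\delta)\ell,(1-\delta)\ell]$ such that, for every $h$, the functions
$$A_\ell=\ell^{-1}\theta_{-k}(F_{h,k}-F_{h,k-1}),\qquad B_\ell=\ell^{-1}\theta_{-k}(F_{h,k+1}-F_{h,k})$$
have $L^2(\nu)$ norms at most $C\delta^{-1/2}$. Choose $h\in[\delta\ell,2\delta\ell]$ in the same way.

The form $\ell^{-1}dF_{h,k}$ lies in $\mathscr C_0$. Test its interior part, from the bonds $h\le b<k$, against local functions. Along a subsequence, this part converges weakly to a form within $C\sqrt\delta$ of the given limit point. It remains to show that the two boundary terms have weak limits in $\operatorname{span}\{\pi_0^i\}$. By symmetry we consider only the right one, which is $\nabla_0A_\ell$.

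*Step 3: the boundary term is bounded.* Let $S=A_\ell+B_\ell$. Then $\|\nabla_0S\|\le\ell^{-1/2}$, and $A_\ell$ is the average of $S$ over $v_1$. Put $\phi=\sqrt{s_0}\,|A_\ell|$. Then
$$\nu(\phi^2)=\nu(s_0A_\ell S)\le\nu\big(\sqrt{s_0}\,\phi\,|S-\Pi_0S|\big)+\nu\big(|S|\,\Pi_0(\sqrt{s_0}\,\phi)\big).$$
The $v_1$-average of $|g_0|^{-1}$ is at most $C/s_0$, so the first term is at most $C\|\phi\|_2\|\nabla_0S\|$. For the second, use $\sqrt{s_0}\le\sqrt{|g_0|}+\sqrt{s_1}$ and result 2; this bounds it by $C\|\phi\|_2\|S\|_2$. Thus $\nu(s_0A_\ell^2)$ is bounded, and so is $\|\nabla_0A_\ell\|$. Along a subsequence, $A_\ell$, $B_\ell$ and $\nabla_0A_\ell$ converge weakly to $A$, $B$ and $\nabla_0A$.

*Step 4: identification.* We have $\partial_bA_\ell\to0$ for $b\le-2$ and $\partial_bB_\ell\to0$ for $b\le-1$. So $A$ is symmetric in $(v_x)_{x<0}$, and $B$ is symmetric in $(v_x)_{x\le0}$. By the Hewitt–Savage law, $A=A(v_0)$ and $B=B(v_1)$.

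Moreover $A(v_0)+B(v_1)$ is invariant under $\Pi_0$, and hence under the exchange of $v_0$ and $v_1$. Therefore $A-B$ is constant and $A$ is a collision invariant. By result 3, $\nabla_0A\in\operatorname{span}\{\pi_0^i\}$. Let $\delta\to0$. $\square$

### B.3 Proof of Lemma 6.1(ii)

Let $\omega_*^i$ be the component of $\pi_0^i$ orthogonal to $\mathscr C_0$. By (2.1) and $O(3)$ invariance,
$$\langle\omega_*^i,\omega_*^k\rangle=\langle\omega_*^i,\pi_0^k\rangle=\mathsf K^0_{ik}.$$
The identity $\langle\zeta_0^i,\nabla_0F\rangle=\nu((\xi_1^i-\xi_0^i)F)$ shows that $\zeta_0^i\perp\mathscr C_0$ and that $\langle\zeta_0^i,\pi_0^k\rangle=\mathsf C^0_{ik}$. Hence
$$\omega_*^i-D_i\zeta_0^i\perp\mathscr C,\qquad(\mathsf C_{ii}^0)^2/\|\zeta_0^i\|^2\le\mathsf K^0_{ii}\le\|\pi_0^i\|^2 .$$
With $\nu(|g_0|)=4/\sqrt\pi$ and $\nu(|g_0|^3)=32/\sqrt\pi$, the inequalities give the bounds on $\eta$ and $\kappa$ stated in Section 2.

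Choose $f^i$ with $\|\pi_0^i+df^i-\omega_*^i\|\le\varepsilon$. Under $\nu$, the normalized velocities $w$ of the block $B=[1,\ell]$ have law $\nu_\ell$ and are independent of $(u_B,T_B)$. Also $(u_B,T_B)\to(0,1)$ in every $L^p$ with $p<\infty$. Therefore, outside a bounded number of bonds near the ends, the shifted forms $\omega_b^i(w)$, $\pi_b^i(w)$ and $\zeta_b^i(w)$ converge in $\mathscr H$, uniformly in $b$, to $\pi_0^i+df^i$, $\pi_0^i$ and $\zeta_0^i$. The forms on the remaining bonds stay bounded. This proves the statements about scalar products.

Finally, let $F_\ell$ be bounded functions on the sphere with $\|\nabla F_\ell\|_\ell=1$. Since $\nu(\sqrt{T_B})\le1$, Lemma B.1 applies to $v\mapsto F_\ell(w)$. Every limit point of $\langle\omega^i-D_i\zeta^i,\nabla F_\ell\rangle_\ell$ is therefore of the form
$$\langle\pi_0^i+df^i-D_i\zeta_0^i,\ \omega\rangle,\qquad\omega\in\mathscr C,\quad\|\omega\|\le1 .$$
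This is at most $\varepsilon$ in absolute value. Bounded functions are dense, so the proof is complete. $\blacksquare$
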